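# The theorems of Borel and Royden without smoothness or completeness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every distance function on Teichmüller space that is invariant under the extended mapping class group and has finite Hausdorff covolume has that group as its full isometry group, apart from the usual exceptional surfaces. The metric need not be complete, Finsler, or even a length metric. This determines the isometry group of the length spectrum metric. We also show that every invariant Riemannian or Finsler metric has discrete isometry group, whatever its volume. Both results come from a theorem on continuous group actions on open aspherical manifolds. It extends Avramidi's theorem from diffeomorphisms to homeomorphisms, and replaces his global hypotheses by a condition on one open subset.

## 1. Introduction

Throughout, $M$ is a connected aspherical topological manifold of dimension $m\ge1$, $X$ is its universal cover, and $\Gamma=\pi_1M$. Lie groups are second countable and may be disconnected. Actions are only assumed continuous.

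### Known results

Borel proved that if $M$ is closed and $\Gamma$ is centerless, then every finite group acting effectively on $M$ injects into $\mathrm{Out}(\Gamma)$ [CR]. For open manifolds, the best results I know are the following.

* Call a smooth $M$ *tame* if it has a complete finite-volume metric whose lift to $X$ has bounded geometry. Avramidi [A1] proved that if $M$ is tame, $\Gamma$ is residually finite and $\chi(M)\neq0$, then $\Gamma$ normalizes no nontrivial compact Lie group of diffeomorphisms of $X$. For irreducible $\Gamma$, he deduced that each complete finite-volume metric is either locally symmetric or has $\Gamma$ of finite index in $\mathrm{Isom}(X)$. For closed manifolds this dichotomy is due to Farb and Weinberger [FW1].
* In [A2] he removed the condition $\chi\ne0$ for locally symmetric manifolds. In [A3] he excluded homotopically trivial $\mathbb Z/p$-actions on a further class, defined by "small singular models" of the boundary.
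* By [FW2] and [A1], Royden's theorem [Ro] holds for every invariant, complete, finite-covolume Finsler metric on Teichmüller space. The Weil–Petersson and Thurston metrics were treated by separate methods [MW, W]. For the length spectrum metric, the question is recorded as open in [Pa, after Problem 4.8].

### New results

Let $U\subset M$ be connected, open and oriented, and let $\Lambda$ be the image of $\pi_1U$ in $\Gamma$. Write $b_j(U)$ for the $L^2$-Betti numbers of the $\Lambda$-cover of $U$. Write $\iota_k(U)$ for the $L^2$-rank of its intersection pairing in degrees $k$ and $m-k$; see §3. We consider two hypotheses.

**(L)** Some finite cover of $M$ contains such a $U$ for which $\Lambda$ is sofic and, for some $k\geq1$, $\iota_k(U)>b_j(U)$ for all $j<k$.

**(S)** $M$ is a finite-volume locally symmetric manifold of noncompact type.

Condition (L) holds if $M$ is tame, $\Gamma$ is sofic and some $L^2$-Betti number of $\Gamma$ is nonzero (Proposition 9). In particular, it holds under the hypotheses of [A1]. It also holds for any aspherical manifold containing one of these as a $\pi_1$-injective open subset, with no assumption on the rest of the manifold or of its fundamental group.

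**Theorem 1.** *Suppose $M$ satisfies (L) or (S).*

*(a) No finite-index subgroup of $\Gamma$ normalizes a nontrivial compact Lie group of homeomorphisms of $X$. Every homotopically trivial periodic homeomorphism of $M$ is the identity.*

*(b) Every Lie group acting properly and effectively on $M$ injects into $\mathrm{Out}(\Gamma)$. It is finite if $M$ has the homotopy type of a finite complex.*

*(c) If a Lie group $H\supset\Gamma$ acts properly and effectively on $X$, then one of the following holds:*

* *(i) $H$ is discrete;*
* *(ii) $H$ is transitive and preserves a Riemannian structure making $X$ a symmetric space of noncompact type;*
* *(iii) a finite-index subgroup of $\Gamma$ lies in a discrete subgroup $\Gamma_1\times\Gamma_2$ of $H$ and meets both factors nontrivially.*

From now on, a *metric* is any distance function inducing the manifold topology. Its *covolume* is the $m$-dimensional Hausdorff measure of a Borel fundamental domain.

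By Lemma 14, parts (b) and (c) apply to the isometry group of every metric of Hausdorff dimension less than $m+2$. This includes all Riemannian and Finsler metrics, complete or not, of any volume. If the covolume is finite, then $[H:\Gamma]<\infty$ in case (i), and $\Gamma$ is virtually a product of two infinite groups in case (iii).

Let $\mathcal T$ be the Teichmüller space of the surface of genus $g$ with $n$ punctures. Put $\xi=3g-3+n$, so $\dim\mathcal T=2\xi$. Let $\mathrm{Mod}^\pm$ be the image of the extended mapping class group in $\mathrm{Homeo}(\mathcal T)$.

**Theorem 2.** *Let $\xi\ge2$, and let $d$ be a metric on $\mathcal T$ invariant under a finite-index subgroup of $\mathrm{Mod}^\pm$.*

*(a) If $d$ has Hausdorff dimension less than $2\xi+2$, then $\mathrm{Isom}(\mathcal T,d)$ is discrete.*

*(b) If $d$ has finite covolume and $(g,n)\neq(1,2)$, then $\mathrm{Isom}(\mathcal T,d)$ is isomorphic to a subgroup of $\mathrm{Mod}^\pm$. It equals $\mathrm{Mod}^\pm$ if $d$ is $\mathrm{Mod}^\pm$-invariant.*

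In (a), discreteness cannot be improved to finite index, by the free product examples in [A1].

**Corollary 3.** *Let $\xi\geq2$ and $(g,n)\ne(1,2)$. Every $\mathrm{Mod}^\pm$-invariant metric bounded above by a multiple of the Teichmüller metric has isometry group $\mathrm{Mod}^\pm$. This applies to the Carathéodory metric and to the length spectrum metric*
$$d_{ls}(x,y)=\sup_{c\text{ simple closed}}\big|\log(\ell_x(c)/\ell_y(c))\big| .$$

For these surfaces, the corollary also gives a single proof of the isometry theorems of Royden, Masur–Wolf and Walsh.

**Theorem 4.** *Let $M$ satisfy (S) and be irreducible, with $m\geq3$. Let $h$ be its locally symmetric metric, normalized by the Killing form.*

*(a) Every finite group of homeomorphisms of $M$ is isomorphic to a subgroup of $\mathrm{Isom}(M,h)$.*

*(b) For every $\Gamma$-invariant metric $d$ on $X$ of Hausdorff dimension less than $m+2$, the group $H=\mathrm{Isom}(X,d)$ satisfies (i) or (ii). In particular, every Riemannian metric on $M$ is either locally symmetric or lifts to a metric with discrete isometry group.*

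*(c) If $H$ is discrete and $d$ has finite covolume, then $[H:\Gamma]\le\mathrm{vol}(M,h)/\varepsilon$, where $\varepsilon>0$ depends only on $(X,h)$.*

**Scope.** I do not remove the approximation hypothesis entirely: (L) still requires the subgroup $\Lambda$ to be sofic. Nor do I claim that (L) and (S) cover all the manifolds of [A3]. The bound on Hausdorff dimension is used only to show that isometry groups are Lie groups. The announced proof of the Hilbert–Smith conjecture [O] would remove that bound, but nothing here relies on it.

**Methods and credit.** The cap product obstruction and the use of $\mathbb Z/p^N$ coefficients come from [A1]. Periodic flats were used in [PS, A2]. The successive elimination of the radical, center and compact factors follows [FW1, FW2]. The new ingredients are:

* a version of the obstruction for wild subsets and arbitrary local systems;
* local systems built from sofic approximations;
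* the use of this same obstruction, in place of lattice theory, to exclude noncompact groups;
* a dimension bound for discrete representations of mapping class groups.

## 2. Spines

We identify local systems on $M$ with $\Gamma$-modules and use sheaf cohomology. Let $o$ be the orientation system. For compact $Q\subset M$, Poincaré duality identifies $H_k(M;V)\to H_k(M,M\setminus Q;V)$ with the restriction
$$H^{m-k}_c(M;V\otimes o)\to H^{m-k}(Q;V\otimes o).$$
It also turns cap products into cup products.

The following is a local-coefficient version of a condition in [A1].

**(⋔)** There is a compact $Q\subset M$ such that, for each prime $p$, some ring $R=\mathbb Z/p^N$ has the following property. For every rank-one local system $L$ over $R$ and every $e\in H^n(M;L)$ with $n\ge1$, there are an $R\Gamma$-module $V$ and a class $a\in H_k(M;V)$, for some $k$, such that
$$e\cap a=0\qquad\text{and}\qquad a\ne0\ \text{ in } H_k(M,M\setminus Q;V).$$

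Call $M$ *tight* if all its finite covers satisfy (⋔) and no finite-index subgroup of $\Gamma$ has a nontrivial solvable normal subgroup. Condition (⋔) descends from a finite cover by Shapiro's lemma. Since $\Gamma$ is torsion-free, $M$ is tight as soon as one finite cover is tight.

We will show that (L) and (S) imply tightness, and prove Theorem 1 for all tight manifolds.

Let $F\subset M$ be closed, with preimage $\tilde F\subset X$. Write $i$ for either inclusion. Call $F$ a *$p$-spine of codimension $n\ge1$* if:

1. $H^*(\tilde F;W)=H^*(\mathrm{pt};W)$ for every $\mathbb F_p$-vector space $W$;
2. $i^!\mathbb F_p\cong\mathbb F_p[-n]$ on $\tilde F$.

**Lemma 5.** *In each of the following cases, $F$ is a $p$-spine.*

*(a) $\tilde F$ is the fixed set of a homeomorphism of order $p$ commuting with $\Gamma$.*

*(b) $M$ is a vector bundle of positive rank over some space, and $F$ is its zero section.*

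*(c) $F$ is closed and $\tilde F$ is a contractible manifold of dimension less than $m$.*

*Proof.* In (b), $\tilde F$ is contractible and $X\cong\tilde F\times\mathbb R^n$, so both conditions hold.

In general, $i^!\mathbb F_p[m]$ is the dualizing complex of $\tilde F$. Thus (2) holds whenever $\tilde F$ is an orientable $\mathbb F_p$-homology manifold of dimension $m-n$. This proves (c).

In (a), the localization theorem says that for large $j$ the restriction
$$W=H^j_{\mathbb Z/p}(X;W)\longrightarrow H^j_{\mathbb Z/p}(\tilde F;W)=\bigoplus_{s\le j}H^s(\tilde F;W)$$
is an isomorphism. This gives (1). By local Smith theory, each component of the fixed set of $\mathbb Z/p$ on an orientable manifold is an orientable $\mathbb F_p$-homology manifold [Bo, Ch. V; Br, V.20]. Its dimension is less than $m$, since the fixed set is nowhere dense by Newman's theorem. ∎

**Proposition 6.** *Let $F$ be a $p$-spine of codimension $n$, and let $R=\mathbb Z/p^N$. There are a rank-one local system $L$ over $R$ and a class $e\in H^n(M;L)$ with the following property. If $\mathcal V$ is a bounded complex of sheaves of $R$-modules with locally constant cohomology, and $\alpha\in H_c^*(M;\mathcal V)$ satisfies $\alpha\cup e=0$, then $\alpha$ maps to zero in $H^*(M;\mathcal V)$.*

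*Proof.* **The class $e$.** Filter $R$ by powers of $p$. By (2), the complex $i^!R$ on $\tilde F$ has a single cohomology sheaf $\mathcal O$, in degree $n$. This sheaf is an $N$-fold extension of constant sheaves $\mathbb F_p$, and its subsheaf killed by $p$ is $\mathbb F_p$.

Since $\tilde F$ is connected and $H^1(\tilde F;\mathbb F_p)=0$, taking global sections is exact on these extensions. Hence $\mathcal O$ is constant. Its stalk has order $p^N$ and exactly $p$ elements killed by $p$, so it is isomorphic to $R$.

The group $\Gamma$ acts on the sections of $\mathcal O$ by a character. Let $L$ be the local system given by the inverse character. On $F$ we then have $i^!L[n]\cong R_F$. Adjunction gives a morphism $\tau:i_*R_F\to L[n]$. Define $e$ to be the composite $R_M\to i_*R_F\to L[n]$. Cup product with $e$ therefore factors as
$$H_c^j(M;\mathcal V)\longrightarrow H^j_c(F;\mathcal V)\xrightarrow{\ \tau\ }H_c^{j+n}(M;\mathcal V\otimes L).\tag{2.1}$$

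**The second map in (2.1) is an isomorphism.** First take $\mathcal V=R\Gamma$. Up to a shift, the map is $H^*_c(X;i_*i^!R)\to H_c^*(X;R)$. The functor $\mathrm{Hom}_R(-,R)$ is exact and faithful. By Verdier duality, the dual maps are
$$\mathrm{Hom}(R_X,R_X[q])\longrightarrow\mathrm{Hom}(i^!R,i^!R[q])\cong H^q(\tilde F;R).$$
Both sides are $R$ for $q=0$ and vanish otherwise, and the identity maps to the identity. This proves the assertion for $R\Gamma$. It follows for all free modules, because $H_c^*$ commutes with direct sums.

Put $T^j(V)=H_c^j(M;\mathrm{Cone}(\tau)\otimes^{\mathbf L}_RV)$. If $V'$ is the kernel of a surjection from a free module onto $V$, then $T^j(V)\cong T^{j+1}(V')$. The functors $T^j$ vanish for $j>m$, so they all vanish. Truncation and the five lemma extend the assertion to bounded complexes.

**Conclusion.** By (1) and filtration by powers of $p$, the space $\tilde F$ is acyclic with coefficients in any $R$-module. The Cartan–Leray spectral sequence shows that $H^*(M;\mathcal V)\to H^*(F;\mathcal V)$ is an isomorphism, first for local systems and then, by truncation, for complexes.

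If $\alpha\cup e=0$, then $\alpha|_F=0$ by (2.1). So $\alpha$ vanishes in $H^*(F;\mathcal V)\cong H^*(M;\mathcal V)$. ∎

Applying this to the Poincaré dual of the class $a$ in (⋔) gives the following.

**Corollary 7.** *If $M$ satisfies (⋔), it has no $p$-spine for any prime $p$.*

## 3. The $L^2$ criterion

Let $\mathrm{rk}$ denote the von Neumann rank of a matrix over $\mathbb Z\Lambda$. For a chain map $f:C\to C'$ of finitely generated free complexes, put
$$\mathrm{rk}_jf=\mathrm{rk}\begin{pmatrix}\partial_j&0\\ f_j&\partial'_{j+1}\end{pmatrix}-\mathrm{rk}\,\partial_j-\mathrm{rk}\,\partial'_{j+1}.\tag{3.1}$$
This is the rank of the induced map on $L^2$-homology. Indeed, the image of the block matrix is an extension of $\mathrm{im}\,\partial_j$ by $f_j(\ker\partial_j)+\mathrm{im}\,\partial'_{j+1}$. For the same reason, the analogous formula computes the length of $\mathrm{im}\,H_j(f)$ in any abelian category with an additive length function.

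Let $\hat U\to U$ be the $\Lambda$-cover, and fix a CW complex homotopy equivalent to $U$. For a finite subcomplex $K$, let $C(K)$ be the cellular chain complex of its induced $\Lambda$-cover $\hat K$. By [Lü, Theorem 6.13],
$$b_j(U)=\sup_K\ \inf_{K'\supset K}\ \mathrm{rk}_j\big(C(K)\to C(K')\big).\tag{3.2}$$

Poincaré duality gives an equivariant quasi-isomorphism $S_c^{m-*}(\hat U)\to S_*(\hat U)$ of singular complexes. Since $C(K)$ is free, the map $C(K)\to S_*(\hat U)$ lifts through it, uniquely up to homotopy. Restricting cochains along the proper map $\hat K\to\hat U$ gives a chain map of finitely generated free complexes
$$D_K:C_*(K)\to C_c^{m-*}(\hat K).$$
By naturality of cap products, for every $\Lambda$-module $V$ the map $D_K\otimes_\Lambda V$ induces
$$H_k(K;V)\to H_k(U;V)\cong H_c^{m-k}(U;V)\to H^{m-k}(K;V).\tag{3.3}$$
Define
$$\iota_k(U)=\sup_K\mathrm{rk}_kD_K .$$

Restriction to a finite-index subgroup multiplies ranks by the index. Hence the inequality in (L) passes to further finite covers.

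**Proposition 8.** *Condition (L) implies that $M$ is tight.*

*Proof.* We may assume that $U\subset M$ and that $M$ is oriented. By the preceding remark, it suffices to prove (⋔) for $M$ and to exclude solvable normal subgroups of $\Gamma$.

**Normal subgroups.** Inducing $D_K$ from $\Lambda$ to $\Gamma$ preserves its rank and gives the duality map of $K\to M$. Up to homotopy, that map factors through the chains of any finite subcomplex of a CW model of $M$ containing the image of $K$. So (3.2) gives $b_k^{(2)}(\Gamma)\ge\iota_k(U)>0$. By the Cheeger–Gromov theorem [Lü, Theorem 7.2], $\Gamma$ has no infinite amenable normal subgroup. It is torsion-free, so it has no nontrivial solvable normal subgroup.

**Choice of $Q$.** By (L) and (3.2), there are $K\subset K'$ and $\delta>0$ with
$$\mathrm{rk}_kD_K\ge\mathrm{rk}_j\big(C(K)\to C(K')\big)+\delta\qquad\text{for all integers }j<k.\tag{3.4}$$
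Let $Q$ be the image of $K$ in $U$. Fix $p$ and $R=\mathbb Z/p^N$, and let $L$ and $e\in H^n(M;L)$ be given. We will choose $N$ depending only on the matrices in (3.4) and on $\delta$.

**A coefficient object.** Choose a sofic approximation $\sigma_s:\Lambda\to\mathrm{Sym}(d_s)$. Replace it by its product with the regular action of the finite group $\mathrm{im}(\Lambda\to\mathrm{Aut}\,L)$. This is again a sofic approximation.

Fix a nonprincipal ultrafilter $\omega$. Consider the abelian category of sequences $E=(E_s)$ of finite $R$-modules of length $O(d_s)$, with the additive function
$$\lambda(E)=\lim_\omega\frac{\mathrm{length}(E_s)}{Nd_s}.$$
Let $\mathcal A$ be its Serre quotient by the objects with $\lambda=0$. Then $\mathcal A$ is an essentially small abelian category, and $\lambda$ descends to it.

Put $W=(R^{d_s})$. The maps $\sigma_s(gh)-\sigma_s(g)\sigma_s(h)$ have images of length $o(d_s)$, so they vanish in $\mathcal A$. Thus $\Lambda$ acts on the object $W$. Because of the regular factor, $W\otimes L\cong W$ equivariantly.

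**Length approximates rank.** Let $A\ne0$ be a matrix over $\mathbb Z\Lambda$, and let $\|A\|$ be the sum of the absolute values of all its coefficients. Let $r_s$ be the rational rank of the integer matrix $\sigma_s(A)$. The sofic approximation theorem [ES] states that $r_s/d_s\to\mathrm{rk}\,A$.

The product of the nonzero elementary divisors of $\sigma_s(A)$ divides every $r_s\times r_s$ minor. It is therefore at most $\|A\|^{r_s}$. Smith normal form gives
$$Nr_s-r_s\log_2\|A\|\ \le\ \mathrm{length}\ \mathrm{im}\big(\sigma_s(A)\bmod p^N\big)\ \le\ Nr_s .$$
By (3.1), each of the finitely many ranks in (3.4) satisfies
$$\big|\lambda\big(\mathrm{im}\,H_j(f\otimes W)\big)-\mathrm{rk}_jf\big|\le c/N,\tag{3.5}$$
where $c$ depends only on the matrices. Choose $N>2c/\delta$.

**The class $a$.** Cap product with a cocycle representing $e|_K$ is a chain map of finitely generated free $R\Lambda$-complexes. It therefore defines a morphism in $\mathcal A$,
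$$\kappa:H_k(K;W)\xrightarrow{\,e\cap\,}H_{k-n}(K;W\otimes L)\to H_{k-n}(K';W\otimes L).$$
Since $W\otimes L\cong W$, (3.4) and (3.5) give
$$\lambda(\mathrm{im}\,\kappa)<\lambda\big(\mathrm{im}\,H_k(D_K\otimes W)\big).$$
So $H_k(D_K\otimes W)$ is nonzero on $\ker\kappa$.

By the Freyd–Mitchell embedding theorem, there is an exact faithful functor $\Phi$ from $\mathcal A$ to abelian groups. Then $V=\Phi(W)$ is an $R\Lambda$-module. All the chain maps above are given by finite matrices, so $\Phi$ carries them to the corresponding maps with coefficients in $V$.

By (3.3), we obtain $a\in H_k(U;V)$ with $e\cap a=0$ whose Poincaré dual is nonzero on $K$, and hence on $Q$. Thus $a\neq0$ in $H_k(U,U\setminus Q;V)$.

Finally, $V$ is a $\Lambda$-direct summand of $V'=\mathbb Z\Gamma\otimes_{\mathbb Z\Lambda}V$. By excision, the image of $a$ in $H_k(M;V')$ satisfies (⋔). ∎

**Proposition 9.** *If $M$ is tame, $\Gamma$ is sofic and some $L^2$-Betti number of $\Gamma$ is nonzero, then (L) holds.*

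*Proof.* Assume $M$ is oriented, and take $U=M$. Let $k$ be least with $b_k(M)>0$. Then $k\geq 1$, since $\Gamma$ is infinite.

Cheeger and Gromov [CG1, CG2] provide an exhaustion by compact codimension-zero submanifolds $M_s$ such that the $L^2$-Betti numbers of the $\Gamma$-covers of $\partial M_s$ tend to zero. (See also the subsection on infinite type in [A1].) The map $D_{M_s}$ corresponds to $H_k(M_s)\to H_k(M_s,\partial M_s)$. The exact sequence of the pair gives
$$\mathrm{rk}_kD_{M_s}\ge b_k(M_s)-b_k(\partial M_s),$$
with all numbers taken over $\Gamma$. By (3.2), $\liminf b_k(M_s)\geq b_k(M)$. Hence $\iota_k(M)\ge b_k(M)>0$, while $b_j(M)=0$ for $j<k$. ∎

## 4. Locally symmetric manifolds

**Proposition 10.** *Condition (S) implies that $M$ is tight.*

*Proof.* Solvable normal subgroups are excluded by Borel density. Let $G=\mathrm{Isom}(X)^0$, of real rank $r$.

After passing to a finite cover, $M$ is a product of compact, rank-one and arithmetic manifolds. Reduction theory compactifies it to $\bar X/\Gamma$, where $\partial\bar X$ is covered by faces whose nonempty intersections are contractible. Let $\Delta$ be their nerve. For an arithmetic factor this is the rational Tits building [BS]. For a rank-one factor it is the set of cusp points. For a product it is the join.

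The $\Gamma$-stabilizer of a $j$-simplex $\sigma$ fixes it pointwise. It lies in the kernel of a homomorphism $\chi_\sigma:P_\sigma\to\mathbb R^{j+1}$, where $P_\sigma\subset G$ is parabolic and $\chi_\sigma$ is surjective on each maximal $\mathbb R$-split torus of $P_\sigma$. These facts hold in all further finite covers too, so it suffices to deduce (⋔) from them.

By Prasad–Raghunathan (see [PS, Proposition 5.1]), some subgroup $A\cong\mathbb Z^r$ of $\Gamma$ acts cocompactly by translations on a maximal flat. Take $N=1$, and let $L$ and $e$ be given. Shrink $A$ so that it acts trivially on $L$, and then replace it by $pA$. The cohomology of a torus is generated in degree one, so now $e|_A=0$.

Taking hyperbolic parts in the Jordan decomposition embeds the stabilizer $A_\sigma$ discretely in a maximal split torus of $P_\sigma$. This does not change the value of $\chi_\sigma$. Hence $\mathrm{rank}\,A_\sigma\le r-j-1$. The Mayer–Vietoris spectral sequence
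$$E^1_{j,t}=\bigoplus_{\sigma\in\Delta_j/A}H_t(A_\sigma;\mathbb F_p)\ \Longrightarrow\ H_{j+t}(\partial\bar X/A;\mathbb F_p)$$
then gives $H_r(\partial\bar X/A;\mathbb F_p)=0$.

Let $Q$ be the complement of an open collar of the boundary. Let $V=\mathbb F_p[\Gamma/A]$, and let $a$ generate $H_r(M;V)=H_r(A;\mathbb F_p)$. Then $e\cap a=0$. Since $H_r(M\setminus Q;V)=0$, the class $a$ is nonzero in $H_r(M,M\setminus Q;V)$. ∎

## 5. Compact groups

In this section and the next, $M$ is tight.

**Proof of Theorem 1(a).** We may pass freely to finite covers. Assume that $M$ is oriented and that $\Gamma$ normalizes a compact Lie group $K\subset\mathrm{Homeo}(X)$.

A finite group normalized by $\Gamma$ is centralized by a finite-index subgroup. It is therefore trivial, by Lemma 5(a) and Corollary 7. Applying this to the subgroups $\{z:z^p=1\}$ of the center of $K^0$ shows that this center is trivial. It remains to exclude the case where $K\neq1$ is connected and centerless, hence semisimple.

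Since $\mathrm{Out}(K)$ is finite, we may assume that $\gamma\in\Gamma$ acts on $K$ as conjugation by $\rho(\gamma)$, for a homomorphism $\rho:\Gamma\to K$. The formula
$$\gamma*x=\rho(\gamma)^{-1}\gamma x$$
defines a second action of $\Gamma$, which commutes with $K$. It is proper because $K$ is compact, and free because $\Gamma$ is torsion-free. Let $M'$ be its quotient.

We do not know that $M'$ is tight, so we compare it with $M$. Put
$$P=(X\times K)/\Gamma,\qquad\gamma(x,k)=(\gamma x,\rho(\gamma)k).$$
The maps $(x,k)\mapsto x$ and $(x,k)\mapsto k^{-1}x$ induce bundles $\pi:P\to M$ and $\pi':P\to M'$ with fiber $K$. Both classify the cover $X\times K\to P$. They therefore give the same pullbacks of $\Gamma$-modules and of cohomology classes of $\Gamma$.

Let $O$ be a relatively compact open neighborhood of the set $Q$ in (⋔). Over $O$, the flat bundle $\pi$ is pulled back from a finite connected complex. Thicken this complex to a compact smooth manifold with boundary. On the flat bundle over that manifold, the invariant volume form of $K$ defines a closed form with nonzero fiber integral. By compactness, some integral cohomology class also has nonzero fiber integral $c\in\mathbb Z$. Its pullback $u$ to $P|_O$ satisfies
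$$\pi_!(u\cup\pi^*x)=\pm c\,x\qquad(x\in H^*(O;V))\tag{5.1}$$
for every local system $V$.

Choose a prime $p\nmid c$ and an element of order $p$ in $K$. By Lemma 5(a), it gives a $p$-spine of $M'$. Take $N$ from (⋔) for $M$, and take $e\in H^n(\Gamma;L)$ from Proposition 6 for $M'$. Condition (⋔) gives $\alpha\in H^*_c(M;V)$ with $\alpha\cup e=0$ and $\alpha|_Q\ne0$.

Now $\pi^*\alpha\in H_c^*(P;V)=H_c^*(M';\mathbf R\pi'_*V)$ is annihilated by $e$. By Proposition 6, it vanishes in $H^*(P;V)$. Equation (5.1) gives $c\,\alpha|_O=0$. This is a contradiction, since $c$ is invertible modulo $p^N$. Thus $K=1$.

Finally, $\Gamma$ is centerless. So a homotopically trivial periodic homeomorphism has a unique lift commuting with $\Gamma$, and that lift is periodic. It is trivial by what we have proved. ∎

**Proof of Theorem 1(b).** Let $H$ act properly and effectively on $M$. The kernel $J$ of $H\to\mathrm{Out}(\Gamma)$ contains $H^0$, so it is closed. By (⋔), there is a class $a\in H_k(M;V)$ not carried by $M\setminus Q$. It is carried by some compact set $Q_1$.

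Each $h\in J$ has a lift commuting with $\Gamma$. This lift acts trivially on $H_*(M;V)$, because the singular chains of $X$ form a free resolution of $\mathbb Z$. So $h(Q_1)$ carries $a$, and must meet $Q$. By properness, $J$ is compact. By (a), it has no elements of prime order. Hence $J=1$, and $H$ is discrete.

If $M$ has finite homotopy type, choose $Q_1$ so that the identity is homotopic to a map into $Q_1$. Then $h(Q_1)$ has the same property for every $h\in H$, so it carries $a$ and meets $Q$. Thus $H$ is compact, and hence finite. ∎

**Corollary 11.** *If a Lie group $H\supset\Gamma$ acts properly and effectively on $X$, then every finite-index subgroup $\Gamma'\le\Gamma$ has trivial centralizer in $H$.*

*Proof.* Apply Theorem 1(b) to the action of $N_H(\Gamma')/\Gamma'$ on $X/\Gamma'$. It shows that the centralizer lies in $\Gamma'$, which is centerless. ∎

## 6. Noncompact groups

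We use two standard facts.

**Auslander's theorem** [Ra, Theorem 8.24]. Let $\Gamma$ be a discrete subgroup of a Lie group, and let $A$ be a closed connected solvable normal subgroup. Then $B=(\overline{\Gamma A})^0$ is solvable. Note that $\Gamma\cap B$ is normal in $\Gamma$ and that $(\Gamma\cap B)A$ is dense in $B$.

**Barycenters.** Suppose a Lie group $H$ acts properly on a locally compact second countable Hausdorff space $Z$, and isometrically on a Hadamard manifold $Y$. Then there is a continuous equivariant map $Z\to Y$. To construct it, choose a cutoff function $c$ for the proper action and a point $y_0\in Y$. Send $z$ to the barycenter of the image of the measure $c(h^{-1}z)\,dh$ under $h\mapsto hy_0$.

**Lemma 12.** *Let $H$ be as in Theorem 1(c), and suppose $G=H^0\ne1$. Then $G$ is semisimple, has trivial center and no compact factors, and $\Gamma\cap G\ne1$.*

*Proof.* **The radical.** Suppose the radical of $G$ is nontrivial. Let $A$ be the closure of the last nontrivial term of its derived series. This is a connected abelian normal subgroup of $H$. Its maximal torus is trivial by Theorem 1(a), so $A$ is a vector group.

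In Auslander's theorem, $\Gamma\cap B=1$ by tightness, so $B=A$. Hence $\Gamma$ embeds discretely in $H/A$, and acts properly and freely on $X/A$.

The action of $A$ on $X$ is proper and free. By the slice theorem, $M\to\Gamma\backslash(X/A)$ is a bundle of affine spaces. A partition of unity gives a section, so $M$ is a vector bundle of positive rank. This contradicts Lemma 5(b) and Corollary 7. Thus $G$ is semisimple.

**Center and compact factors.** A finite-index subgroup of $\Gamma$ acts on $G$ by inner automorphisms, and so centralizes $Z(G)$. By Corollary 11, $Z(G)=1$. The product of the compact factors is normal in $H$, so it is trivial by Theorem 1(a).

**Intersection with $\Gamma$.** Let $Y$ be the symmetric space of $G$. The group $H$ acts isometrically on $Y$ through conjugation. For $y\in Y$, let $\mathfrak p_y\subset\mathfrak g$ be the space of infinitesimal transvections at $y$.

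Suppose $\Gamma\cap G=1$. Then $\Gamma$ acts properly on $X/G$. Barycenters give an $H$-map $\beta:X\to Y$ and a $\Gamma$-map $\varphi:X/G\to Y$. Put $\tilde F=\{x:\beta(x)=\varphi(Gx)\}$, and consider
$$\{(x,v):x\in\tilde F,\ v\in\mathfrak p_{\beta(x)}\}\longrightarrow X,\qquad(x,v)\longmapsto\exp(v)x .$$
This map is $\Gamma$-equivariant, and it has the following continuous inverse. Given $x'\in X$, put $y=\varphi(Gx')$. Take the unique $v\in\mathfrak p_y$ with $\exp(v)y=\beta(x')$, and set $x=\exp(-v)x'$.

So $M$ is a vector bundle of rank $\dim Y>0$ over $\tilde F/\Gamma$. This is again a contradiction. ∎

**Proof of Theorem 1(c).** Suppose $G=H^0\neq1$. By Lemma 12, $G=\mathrm{Aut}(\mathfrak g)^0$, and $\Gamma\cap G$ is infinite. Let $G_1\ne1$ be the identity component, in the Lie topology, of the Zariski closure of $\Gamma\cap G$.

The group $\Gamma$ normalizes $G_1$, and $\Gamma G_1\cap G$ is a finite union of cosets of $G_1$. So $\Gamma G_1$ is a closed subgroup with identity component $G_1$. Lemma 12, applied to $\Gamma G_1$, shows that $G_1$ is semisimple and centerless, with no compact factors.

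Shrink $\Gamma$ so that it acts on $G_1$ by inner automorphisms. Then $\Gamma G_1=G_1\times\Gamma_2$, where the centralizer $\Gamma_2$ of $G_1$ in $\Gamma G_1$ is discrete. Let $\Gamma_1$ be the projection of $\Gamma$ to $G_1$.

The group $\Gamma_1$ normalizes the discrete group $\Gamma\cap G_1$, whose Zariski closure still contains $G_1$. The identity component of $\overline{\Gamma_1}$ therefore centralizes $\Gamma\cap G_1$, and hence centralizes $G_1$. So $\Gamma_1$ is discrete. If $\Gamma\cap\Gamma_2\neq1$, then (iii) holds.

Otherwise $\Gamma\cong\Gamma_1$ acts properly and freely on the symmetric space $Y_1$ of $G_1$. Choose a $\Gamma G_1$-map $\beta:X\to Y_1$, and put $Z=\beta^{-1}(y)$ for some $y\in Y_1$. The map $(v,z)\mapsto\exp(v)z$ is a homeomorphism $\mathfrak p_y\times Z\to X$ that trivializes $\beta$. In particular, $Z$ is contractible.

Thus $M\to Y_1/\Gamma$ is a bundle with contractible fiber, and so has a section. The image of the section is closed, and its preimage in $X$ is a copy of $Y_1$. Lemma 5(c) and Corollary 7 force $\dim Y_1=m$. By invariance of domain the section is onto, so $\beta$ is a homeomorphism.

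Now $H$ acts transitively with compact stabilizers, so it preserves a Riemannian metric on the homogeneous space $X=Y_1$. This metric is $G_1$-invariant, hence symmetric. So (ii) holds. ∎

## 7. Mapping class groups

Let $\Gamma$ be a torsion-free finite-index subgroup of the mapping class group of a surface of complexity $\xi\ge1$. Then $\mathcal T/\Gamma$ is tame and has nonzero Euler characteristic [Mc], and $\Gamma$ is residually finite [Iv]. By Propositions 9 and 8, $\mathcal T/\Gamma$ is tight.

We also need the following fact.

$(*)$ *No two nontrivial normal subgroups of $\Gamma$ commute.*

Indeed, a nontrivial normal subgroup contains a pseudo-Anosov element, whose centralizer in $\Gamma$ is cyclic [Iv]. But $\Gamma$ has no nontrivial cyclic normal subgroup.

The next proposition excludes invariant symmetric metrics on $\mathcal T$ of any covolume.

**Proposition 13.** *Suppose $\Gamma$ embeds discretely in a connected centerless semisimple Lie group $S$ without compact factors. Then the symmetric space $Y$ of $S$ has dimension at least $3\xi-1$.*

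*Proof.* We induct on $\xi$. For $\xi=1$ we have $S\ne1$, so $\dim Y\ge2$.

Let $\xi\ge2$. Choose a nonseparating curve if $g\geq1$, or a curve enclosing two punctures if $g=0$. Cutting along it shows that a finite-index subgroup $\Gamma_c$ of its $\Gamma$-stabilizer is a central extension
$$1\to\langle t\rangle\to\Gamma_c\to\Gamma'\to1 .$$
Here $t$ is a nontrivial power of the Dehn twist, and $\Gamma'$ is a torsion-free finite-index subgroup of a mapping class group of complexity $\xi-1$.

The centralizer of $t$ in $S$ has finitely many components. Let $C$ be its identity component. Replace $\Gamma_c$ by $\Gamma_c\cap C$, and replace $\Gamma'$ by the image of this subgroup. The kernel $Z=\Gamma_c\cap\langle t\rangle$ is central in $C$. It contains every solvable normal subgroup of $\Gamma_c$, because $\Gamma'$ has no nontrivial one.

Apply Auslander's theorem to $\Gamma_c$ and the radical $A$ of $C$. Since $\Gamma_c\cap B\subset Z$, the connected group $B/A$ is central in the semisimple group $C/A$. It is therefore trivial, and $\Gamma_c$ has discrete image in $C/A$.

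The center of $C/A$ is finite, since $C$ is linear. The map from $\Gamma_c$ to the adjoint group of $C/A$ thus has discrete image. Its kernel is solvable and contains $Z$, so it equals $Z$. As $\Gamma'$ is torsion-free, it still embeds discretely after we discard the compact factors.

Let $\mathfrak l$ be the sum of the noncompact simple factors of a Levi subalgebra of $\mathrm{Lie}(C)$. By Mostow's theorem, we may choose a Cartan decomposition $\mathfrak s=\mathfrak k\oplus\mathfrak p$ compatible with $\mathfrak l$. The induction hypothesis gives
$$\dim(\mathfrak l\cap\mathfrak p)\ge3\xi-4 .$$

The centralizer of $\mathfrak l$ in $S$ has finitely many components and is stable under the Cartan involution. It is noncompact because it contains $t$. Hence some nonzero $v\in\mathfrak p$ commutes with $\mathfrak l$. Let $\mathfrak m\oplus\mathfrak a\oplus\mathfrak n$ be the Langlands decomposition of the proper parabolic subalgebra defined by $v$. Then $\mathfrak l\subset\mathfrak m$, and
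$$\dim Y=\dim(\mathfrak m\cap\mathfrak p)+\dim\mathfrak a+\dim\mathfrak n\ \ge\ \dim(\mathfrak l\cap\mathfrak p)+2 .$$

Suppose equality holds. Then $\dim\mathfrak n=1$. The only simple real Lie algebra with a subalgebra of codimension one is $\mathfrak{sl}_2(\mathbb R)$, so $\mathfrak s=\mathfrak{sl}_2(\mathbb R)\oplus\mathfrak m$. Also $\mathfrak m\cap\mathfrak p=\mathfrak l\cap\mathfrak p$. Since $\mathfrak m$ has no compact factors, it is generated by $\mathfrak m\cap\mathfrak p$, so $\mathfrak m=\mathfrak l$.

Consequently $t$ lies in the factor $\mathrm{PSL}_2(\mathbb R)$. By $(*)$, the projection of $\Gamma$ to this factor is injective. But the centralizer of $t$ in $\mathrm{PSL}_2(\mathbb R)$ is abelian, whereas $\Gamma_c$ is not. So the inequality is strict, and $\dim Y\ge3\xi-1$. ∎

## 8. Isometry groups

**Lemma 14.** *(a) If a metric on a connected $m$-manifold has Hausdorff dimension less than $m+2$, then its isometry group is a Lie group acting properly.*

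*(b) A $\Gamma$-invariant metric on $X$ of finite covolume has Hausdorff dimension $m$. Moreover, $\Gamma$ has finite index in every discrete group of isometries containing it.*

*Proof.* Part (a) is the argument of Repovš and Ščepin [RS]. The isometry group of a connected locally compact metric space is locally compact and acts properly (van Dantzig–van der Waerden; see [KN, §I.4]). If it is not a Lie group, it contains a copy of the $p$-adic integers $\mathbb Z_p$, by the theorems of Gleason–Yamabe and Newman (see [Pd, §1]).

By Yang's theorem [Y], the orbit space of an effective $\mathbb Z_p$-action on an $m$-manifold has covering dimension at least $m+2$. But with the quotient metric, this orbit space is a 1-Lipschitz image of the manifold. Its Hausdorff dimension, and hence its covering dimension [HW, Ch. VII], is less than $m+2$. This is a contradiction.

For (b), the $m$-dimensional Hausdorff measure is $\sigma$-finite by hypothesis. It is positive on nonempty open sets by [HW, Ch. VII]. This gives the dimension.

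Let $H\supset\Gamma$ be a discrete group of isometries. Choose a small ball $O$ about a point $x$ so that $hO\cap O=\emptyset$ for all $h$ outside the finite stabilizer $H_x$. As $h$ ranges over representatives of $\Gamma\backslash H/H_x$, the balls $hO$ embed disjointly in $M$. They have the same positive measure. So there are finitely many double cosets, and $[H:\Gamma]<\infty$. ∎

**Proof of Theorem 2.** Choose a torsion-free finite-index subgroup $\Gamma$ of the mapping class group preserving $d$. By Lemma 14, Theorem 1(c) applies to $H=\mathrm{Isom}(\mathcal T,d)$. Case (iii) is excluded by $(*)$. Case (ii) is excluded by Proposition 13, applied to a finite-index subgroup of $\Gamma$, since $3\xi-1>2\xi$. This proves (a).

In (b), Lemma 14 and part (a) give $[H:\Gamma]<\infty$. Conjugation defines a homomorphism from $H$ to the abstract commensurator $\mathrm{Comm}(\Gamma)$. It is injective by Corollary 11.

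By the theorem of Ivanov and Korkmaz, conjugation identifies $\mathrm{Mod}^\pm$ with $\mathrm{Comm}(\Gamma)$ when $\xi\geq2$ and $(g,n)\neq(1,2)$ [Iv, §§8.5, 9.2]. We obtain an injection $H\to\mathrm{Mod}^\pm$ that is the identity on $H\cap\mathrm{Mod}^\pm$. If $H\supset\mathrm{Mod}^\pm$, this forces $H=\mathrm{Mod}^\pm$. ∎

**Proof of Corollary 3.** The Teichmüller metric $d_T$ is bi-Lipschitz to McMullen's metric, which has finite covolume [Mc]. Hence every invariant metric $d\le Cd_T$ has finite covolume, and Theorem 2(b) applies.

The length spectrum metric is invariant and induces the usual topology. Wolpert's inequality gives $d_{ls}\le2d_T$.

The Carathéodory metric is invariant under holomorphic and antiholomorphic automorphisms, and is at most $d_T$ by the Schwarz lemma. It induces the usual topology because $\mathcal T$ is a bounded domain. ∎

The Weil–Petersson metric also satisfies $d_{WP}\leq Cd_T$ (see [HOPP, §1]), and every isometry of Thurston's asymmetric metric preserves its symmetrization $d_{ls}$. This recovers the theorems of [MW] and [W].

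**Proof of Theorem 4.** Part (a) follows from Theorem 1(b) and Mostow–Prasad–Margulis rigidity, which gives $\mathrm{Out}(\Gamma)\cong\mathrm{Isom}(M,h)$.

A nontrivial normal subgroup of an irreducible lattice in $\mathrm{Isom}(X,h)^0$ is Zariski dense, by Borel density and irreducibility [Ra, Ch. V]. It therefore has trivial centralizer. This excludes case (iii) of Theorem 1(c). In case (ii), the proof of that theorem shows that $X$ is the symmetric space of a semisimple subgroup $G_1\subset H$. Every $G_1$-invariant Riemannian metric is symmetric. This proves (b).

In (c), Lemma 14 gives a finite-index subgroup $\Gamma'\leq\Gamma$ that is normal in $H$. By Corollary 11, $H$ injects into $\mathrm{Aut}(\Gamma')$. By rigidity, $\mathrm{Aut}(\Gamma')$ is the normalizer of $\Gamma'$ in $\mathrm{Isom}(X,h)$, which is a lattice. By the Kazhdan–Margulis theorem [Ra, Ch. XI], all such lattices have covolume at least some $\varepsilon>0$. Thus $[H:\Gamma']\le\mathrm{vol}(X/\Gamma',h)/\varepsilon$. Dividing by $[\Gamma:\Gamma']$ proves (c). ∎

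## References

[A1] G. Avramidi, *Smith theory, $L^2$ cohomology, isometries of locally symmetric manifolds and moduli spaces of curves*, Duke Math. J. 163 (2014); arXiv:1106.1704.

[A2] G. Avramidi, *Periodic flats and group actions on locally symmetric spaces*, Geom. Topol. 17 (2013); arXiv:1108.0317.

[A3] G. Avramidi, *Incompressible fillings of manifolds*, arXiv:1701.00309.

[Bo] A. Borel et al., *Seminar on Transformation Groups*, Princeton, 1960.

[Br] G. Bredon, *Sheaf Theory*, 2nd ed., Springer, 1997.

[BS] A. Borel, J.-P. Serre, *Corners and arithmetic groups*, Comment. Math. Helv. 48 (1973).

[CG1] J. Cheeger, M. Gromov, *Bounds on the von Neumann dimension of $L^2$-cohomology and the Gauss–Bonnet theorem for open manifolds*, J. Differential Geom. 21 (1985).

[CG2] J. Cheeger, M. Gromov, *Chopping Riemannian manifolds*, in Differential Geometry, Pitman Monographs 52, 1991.

[CR] P. Conner, F. Raymond, *Manifolds with few periodic homeomorphisms*, Lecture Notes in Math. 299, 1972.

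[ES] G. Elek, E. Szabó, *Hyperlinearity, essentially free actions and $L^2$-invariants. The sofic property*, Math. Ann. 332 (2005).

[FW1] B. Farb, S. Weinberger, *Isometries, rigidity and universal covers*, Ann. of Math. 168 (2008).

[FW2] B. Farb, S. Weinberger, *The intrinsic asymmetry and inhomogeneity of Teichmüller space*, Duke Math. J. 155 (2010).

[HOPP] Y. Huang, K. Ohshika, H. Pan, A. Papadopoulos, *The earthquake metric on Teichmüller space*, arXiv:2404.19515.

[HW] W. Hurewicz, H. Wallman, *Dimension Theory*, Princeton, 1941.

[Iv] N. Ivanov, *Mapping class groups*, in Handbook of Geometric Topology, North-Holland, 2002.

[KN] S. Kobayashi, K. Nomizu, *Foundations of Differential Geometry I*, Interscience, 1963.

[Lü] W. Lück, *$L^2$-Invariants: Theory and Applications to Geometry and K-Theory*, Springer, 2002.

[Mc] C. McMullen, *The moduli space of Riemann surfaces is Kähler hyperbolic*, Ann. of Math. 151 (2000).

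[MW] H. Masur, M. Wolf, *The Weil–Petersson isometry group*, Geom. Dedicata 93 (2002).

[O] OpenAI, *The Hilbert–Smith conjecture in every finite dimension*, preprint, 2026, github.com/openai/math.

[Pa] A. Papadopoulos, *Actions of mapping class groups*, arXiv:1407.5755.

[Pd] J. Pardon, *The Hilbert–Smith conjecture for three-manifolds*, J. Amer. Math. Soc. 26 (2013).

[PS] A. Pettet, J. Souto, *Periodic maximal flats are not peripheral*, arXiv:0909.2899.

[Ra] M. S. Raghunathan, *Discrete Subgroups of Lie Groups*, Springer, 1972.

[Ro] H. Royden, *Automorphisms and isometries of Teichmüller space*, Ann. of Math. Studies 66, 1971.

[RS] D. Repovš, E. Ščepin, *A proof of the Hilbert–Smith conjecture for actions by Lipschitz maps*, Math. Ann. 308 (1997).

[W] C. Walsh, *The horoboundary and isometry group of Thurston's Lipschitz metric*, arXiv:1006.2158.

[Y] C.-T. Yang, *$p$-adic transformation groups*, Michigan Math. J. 7 (1960).
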